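\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
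\newcommand{\sQ}{\mathcal Q}
\newcommand{\sS}{\mathcal S}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\pz}{\pi_0^{\A^1}}
\newcommand{\LA}{L_{\A^1}}
\newcommand{\pl}{\rightsquigarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{$\A^1$-homotopy types of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A problem of Asok and Morel asks for the classification of smooth proper varieties up to $\A^1$-weak equivalence. We solve it in dimension two over an algebraically closed field of characteristic $0$; the answer was known for rational surfaces and for $\P^1$-bundles. A surface birationally ruled over a curve of genus $>0$ is classified by the curve, the normal bundle data of the singular fibers, and a parity. As a consequence, two smooth projective surfaces are $\A^1$-weakly equivalent if and only if they are $\A^1$-$h$-cobordant. We also construct a smooth projective variety on which the iterations of the functor of $\A^1$-chain connected components never stabilize, which answers a question of Balwe and Sawant.
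\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Morel and Voevodsky \cite{MV} attach to every smooth variety over a field $k$ a homotopy type, which is an object of the $\A^1$-homotopy category $\sH(k)$. It determines the Chow ring, the algebraic $K$-theory and the motive of the variety. As in the topology of manifolds, one would like to know exactly how much geometry this homotopy type retains. The following problem is the starting point of \cite{AM}.

\begin{problem}[Asok--Morel]\label{problem}
Classify smooth proper $k$-varieties up to $\A^1$-weak equivalence.
\end{problem}

The geometric source of weak equivalences proposed in \cite{AM} is the notion of an \emph{$\A^1$-$h$-cobordism}. This is a proper surjective morphism $\sX\to\A^1$ from a smooth variety whose fibers over $0$ and $1$ are smooth and include into $\sX$ by $\A^1$-weak equivalences. Two varieties are \emph{$\A^1$-$h$-cobordant} if they are joined by a chain of these.

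Let $k$ be algebraically closed. Asok and Morel solved Problem \ref{problem} for curves and for rational surfaces. Rational surfaces have only countably many homotopy types, each of which is a single $\A^1$-$h$-cobordism class. Projective bundles over a curve were classified by Hogadi and Yadav \cite{HY}, and $\P^1$-bundles over $\P^2$ were studied by Asok, Kebekus and Wendt \cite{AKW}. The difficult case left in dimension two is that of blowups of irrational ruled surfaces. Balwe and Sawant \cite{BS} showed that for these, even the sheaf $\pz$ of $\A^1$-connected components is sensitive to the singular fibers.

Our main result is the solution of Problem \ref{problem} for all surfaces in characteristic $0$. It involves an invariant of a birationally ruled surface $X\to C$ that we call its \emph{plumbing} (Definition \ref{def plumbing}). This consists of the components of the singular fibers, their normal bundles, the way these bundles fit together at the nodes, and the leading term of $X\to C$ along each component. An isomorphism of plumbings is \emph{even} if, on contracting corresponding curves, one arrives at $\P^1$-bundles $\P(\sE)$ and $\P(\sE')$ with $\deg\sE\equiv\deg\sE'\pmod 2$.

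\begin{theorem}\label{main}
Let $X$ and $X'$ be smooth projective surfaces over an algebraically closed field of characteristic $0$. Then $X$ and $X'$ are $\A^1$-weakly equivalent if and only if they are $\A^1$-$h$-cobordant. This happens exactly in the following cases:
\begin{enumerate}[label=$(\alph*)$]
\item both are rational, with the same Picard number and intersection forms of the same parity;
\item both are birationally ruled over curves of genus $>0$, and for some identification of the two curves there is an even isomorphism between their plumbings;
\item neither is birationally ruled, and they are isomorphic.
\end{enumerate}
\end{theorem}

Case $(a)$ is the theorem of Asok and Morel, and case $(c)$ follows quickly from \cite{BHS}. Most of the paper is devoted to case $(b)$, in the following more precise form.

\begin{theorem}\label{ruled}
Let $X$ and $X'$ be smooth projective surfaces over an algebraically closed field of characteristic $0$, birationally ruled over curves $C$ and $C'$ of genus $>0$.
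\begin{enumerate}[label=$(\alph*)$]
\item The sheaves $\pz(X)$ and $\pz(X')$ are isomorphic if and only if the plumbings of $X$ and $X'$ are isomorphic over some isomorphism $C\simeq C'$.
\item The surfaces $X$ and $X'$ are $\A^1$-weakly equivalent if and only if there is an even such isomorphism of plumbings. In this case they are joined by a single $\A^1$-$h$-cobordism, which is smooth and projective over $\A^1$.
\end{enumerate}
\end{theorem}

Thus the sheaf $\pz$ determines the homotopy type of an irrational surface up to two possibilities. In contrast with the rational case, the homotopy types within one birational class have moduli of arbitrarily large dimension. For instance, if one blows up points on one fiber of $C\times\P^1$, then the homotopy type remembers their cross-ratios (Example \ref{example}).

Our methods also settle a question about $\pz$ in higher dimensions. Let $\sS(X)$ be the sheaf of $\A^1$-chain connected components of $X$, and let $\sL(X)=\varinjlim_n\sS^n(X)$. The following is \cite[Question 1.4]{BS}.

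\begin{question}[Balwe--Sawant]\label{question}
For a scheme $X$, is $\sL(X)$ always isomorphic to $\sS^n(X)$ for some $n$?
\end{question}

It is conjectured in \cite[Remark 6.3]{BS} that $n=\dim X$ suffices when $X$ is smooth and projective. It is known that no single $n$ works for all sheaves \cite{BRS} or for all varieties \cite{Gupta}, but the examples there depend on $n$.

\begin{theorem}\label{iterations}
Over any algebraically closed field of characteristic $0$, there is a smooth projective variety $X$ such that $\sS^n(X)\to\sS^{n+1}(X)$ is not an isomorphism for any $n$. In particular, no $\sS^n(X)$ is isomorphic to $\sL(X)$.
\end{theorem}

The paper is organized as follows. Section \ref{sec base} shows that over an $\A^1$-rigid base, $\A^1$-localization can be computed on smaller sites, and treats non-uniruled varieties. In Section \ref{sec geometry} we define plumbings and realize every even isomorphism of plumbings by a family of surfaces over $\A^1$. In Section \ref{sec rigidity} we recover the plumbing of $X$ from $\sL(X)$. This builds on an idea from \cite[Section 3]{BS}: homotopies preserve the pullbacks of the components of a fiber, and cannot move along a component that carries two nodes. In Section \ref{sec cobordism} we prove that the families of Section \ref{sec geometry} are $\A^1$-$h$-cobordisms. This is the most delicate step, because they need not be locally trivial over $C$. Theorems \ref{main} and \ref{ruled} are proved in Section \ref{sec general}, and Theorem \ref{iterations} in Section \ref{sec iterations}. We do not assume anywhere that $\pz$ is $\A^1$-invariant, which fails for general spaces \cite{Ayoub}.

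\subsection*{Conventions and notation}
The field $k$ is algebraically closed of characteristic $0$. Schemes are separated and of finite type over $k$, and $Sm/T$ is the category of smooth $T$-schemes. Sheaves are taken in the Nisnevich topology, and colimits of presheaves of spaces are homotopy colimits. A presheaf $\sF$ is \emph{$\A^1$-invariant} if $\sF(V)\simeq\sF(V\times\A^1)$ for all $V$. A scheme is \emph{$\A^1$-rigid} if it represents an $\A^1$-invariant sheaf on $Sm/k$.

A \emph{surface} is smooth, projective and connected. It is \emph{ruled over} a smooth projective curve $C$ if it is given a morphism to $C$ with general fiber $\P^1$. We use the following standard facts (see \cite{Beauville}). A surface is rational, or ruled over a curve of genus $>0$, or not uniruled. The reduced fibers of a ruled surface are trees of smooth rational curves with normal crossings, and every singular fiber contains a $(-1)$-curve. If all fibers are smooth, the surface is $\P(\sE)$ for a vector bundle $\sE$ of rank $2$, and every section has self-intersection $\equiv\deg\sE\pmod2$.

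\section{\texorpdfstring{$\A^1$}{A1}-connected components over a rigid base}\label{sec base}

\subsection{Preliminaries}
For a sheaf of sets $\sF$, let $\sS(\sF)$ be the sheafification of $V\mapsto\sF(V)/\!\sim$, where $\sim$ is generated by $h|_{V\times0}\sim h|_{V\times1}$ for $h\in\sF(V\times\A^1)$. We need the following facts about $\sL(\sF)=\varinjlim\sS^n(\sF)$.

\begin{theorem}[{\cite[Theorems 1 and 2, Section 2]{BHS}}]\label{BHS}
The sheaf $\sL(\sF)$ is $\A^1$-invariant. Every morphism from $\sF$ to an $\A^1$-invariant sheaf of sets factors uniquely through $\sL(\sF)$, and also uniquely through $\pz(\sF)$. If $X$ is a proper scheme and $K/k$ is a finitely generated field extension, then $\sL(X)(K)=\sS(X)(K)$.
\end{theorem}

In particular $\sL(\pz(X))=\sL(X)$. So an $\A^1$-weak equivalence, or just an isomorphism of the sheaves $\pz$, induces an isomorphism on $\sL$. We write $[h]\in\sL(X)(V)$ for the class of a morphism $h\colon V\to X$.

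\begin{notation}\label{lifts}
Let $X,X'$ be smooth and let $\varphi\colon\sL(X)\to\sL(X')$ be an isomorphism. Since $X\to\sL(X)$ and $X'\to\sL(X')$ are epimorphisms, there are Nisnevich covers $e\colon U\to X$ and $e'\colon U'\to X'$, and morphisms $f\colon U\to X'$ and $g\colon U'\to X$, with $[f]=\varphi[e]$ and $[g]=\varphi^{-1}[e']$. The scheme $U''=U\times_{f,X',e'}U'$ is a Nisnevich cover of $X$, and
\begin{align}
[f\circ pr_1]&=[f\circ pr_2]\quad\text{on }U\times_XU,\label{cocycle}\\
[g\circ pr_2]&=[e\circ pr_1]\quad\text{on }U''.\label{inverse}
\end{align}
The same holds with the roles of $X$ and $X'$ exchanged.
\end{notation}

\subsection{Restriction to test categories}
Let $B$ be a smooth $\A^1$-rigid variety. A \emph{test category} over $B$ is one of the following:
\begin{itemize}
\item the category $Fl/B$ of flat $B$-schemes that are smooth over $k$, with all $B$-morphisms;
\item the category $Sm/T$, where $T$ is smooth over $k$ and $T\to B$ is any morphism.
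\end{itemize}
A test category $\sC$ contains every scheme smooth over one of its objects. So the Nisnevich sheafification $L_{Nis}$, the singular construction $\Sing$, the $\A^1$-localization $\LA$, and the functors $\sS$ and $\sL$ are defined for presheaves on $\sC$. As on $Sm/k$, the functor $\LA$ is the colimit of the iterates of $L_{Nis}\circ\Sing$, because Nisnevich descent and $\A^1$-invariance are preserved by filtered colimits.

If $\sF$ is a presheaf on $Sm/k$ with a morphism to $B$, let $\sF|_\sC(V)$ be the fiber of $\sF(V)\to B(V)$ over the structure morphism of $V\in\sC$.

\begin{lemma}\label{restriction}
Let $X$ be a $B$-scheme and let $\sC$ be a test category.
\begin{enumerate}[label=$(\alph*)$]
\item We have $(\LA X)|_\sC\simeq\LA(X|_\sC)$, $\ \sS^n(X)|_\sC=\sS^n(X|_\sC)$ and $\sL(X)|_\sC=\sL(X|_\sC)$.
\item If $\rho\colon X|_\sC\to\sQ$ is a morphism to an $\A^1$-invariant sheaf of sets on $\sC$, then $\rho(h)$ depends only on $[h]$.
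\item Suppose that $B$ is a curve. A $B$-morphism $X\to X'$ is an $\A^1$-weak equivalence if it is one on $Fl/B$ and on the reduced fibers over all closed points of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\sF\mapsto\sF|_\sC$ commutes with colimits. It commutes with sheafification, since $B$ is a sheaf and both sheafifications are computed on the small Nisnevich sites of the objects of $\sC$. It commutes with $\Sing$, since every morphism $V\times\A^n\to B$ factors through $V$. This proves $(a)$, and $(b)$ follows. A morphism from a smooth connected scheme to a smooth curve is flat or constant. So under the hypotheses of $(c)$, part $(a)$ shows that $\LA X(V)\to\LA X'(V)$ is an equivalence over every element of $B(V)$, for every connected $V$.
\end{proof}

\subsection{Non-uniruled varieties}

\begin{proposition}\label{nonuniruled}
Let $X$ and $X'$ be smooth projective varieties of the same dimension, with $X$ not uniruled. If $\sL(X)\simeq\sL(X')$, then $X$ and $X'$ are isomorphic.
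\end{proposition}

\begin{proof}
Let $Y$ be projective and not uniruled. Suppose that $h_1,h_2\colon V\to Y$ satisfy $[h_1]=[h_2]$, and that $h_1$ is dominant on each component of $V$. We observe that $h_1=h_2$. Indeed, by Theorem \ref{BHS}, at a generic point $\Spec K$ of $V$ the two maps are joined by a chain of homotopies $\A^1_K\to Y$. The first nonconstant member of this chain would be dominant, and would make $Y$ uniruled.

We use Notation \ref{lifts}. The observation and \eqref{inverse} give $g\circ pr_2=e\circ pr_1$. All the schemes involved have the same dimension. Hence each component of $U''$ dominates a component of $U'$ on which $g$ is dominant. It follows that $f$ is dominant on every component of $U$. Then every component of $U'$ meets the image of $U''$, so $g$ is dominant on all of them. One of them is birational to $X'$, so $X'$ is not uniruled. Now the observation, applied to \eqref{cocycle}, \eqref{inverse} and their counterparts, shows that $f$ and $g$ descend to mutually inverse morphisms.
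\end{proof}

\section{Geometry of singular fibers}\label{sec geometry}

\subsection{Plumbings}

\begin{notation}
Fix a smooth projective curve $C$ of genus $>0$, a nonempty finite set $\Delta\subset C(k)$, and a local parameter $t$ at each point of $\Delta$. We consider surfaces $X$ ruled over $C$ whose singular fibers lie over $\Delta$. A \emph{line} on $X$ is an irreducible component of a fiber over $\Delta$, and a \emph{node} is a point where two lines meet.

For a line $F$, let $m_F$ be its multiplicity in the fiber and let $N_F$ be its normal bundle. If $x$ is a local equation of $F$ and $t=ux^{m_F}$, put
\[
\lambda_F=u|_F\,(dx)^{m_F}\colon N_F\to\A^1 .
\]
This does not depend on $x$. As a section of $N_F^{\otimes-m_F}$, it has divisor $\sum_{G\neq F}m_G\,(F\cap G)$.
\end{notation}

Let $F\subset X$ and $F'\subset X'$ be lines. Let $\nu_F\colon N_F\to N_{F'}$ be an isomorphism of line bundles covering an isomorphism $F\to F'$, which takes a point $p$ to $p'$. A linear isomorphism $\tau\colon T_pX\to T_{p'}X'$ is \emph{compatible with} $\nu_F$ if it restricts to the derivative $T_pF\to T_{p'}F'$ and induces $\nu_F$ on the quotient $N_F(p)=T_pX/T_pF$.

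\begin{definition}\label{def plumbing}
An \emph{isomorphism of plumbings} $\nu\colon X\pl X'$ consists of a bijection $F\mapsto F'$ between the lines over each point of $\Delta$, preserving multiplicities and incidence, together with isomorphisms $\nu_F\colon N_F\to N_{F'}$ as above, such that:
\begin{enumerate}[label=(P\arabic*)]
\item $\lambda_{F'}\circ\nu_F=\lambda_F$ for every line $F$;
\item for every node $p=F\cap G$, both $\nu_F$ and $\nu_G$ take $p$ to $p'=F'\cap G'$, and some isomorphism $T_pX\to T_{p'}X'$ is compatible with both of them.
\end{enumerate}
Divisors $D$ on $X$ and $D'$ on $X'$ \emph{match} if $D\cdot F=D'\cdot F'$ for all lines $F$. We call $\nu$ \emph{even} if $D^2\equiv D'^2\pmod 2$ whenever $D$ and $D'$ match.
\end{definition}

The definition does not depend on the parameters $t$. The isomorphism in (P2) is unique, since $T_pX=T_pF\oplus T_pG$. On a smooth fiber, $\lambda_F$ trivializes $N_F$, so $\nu_F$ amounts to an arbitrary isomorphism $F\to F'$.

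\begin{remark}\label{initial}
Let $p$ be a point on a line $F$. The initial form of $t$ at $p$ is a homogeneous polynomial on $T_pX$. It is $a\,x^{m_F}y^{m_G}$ if $p$ is a node $F\cap G$ with local equations $x,y$, and $a\,x^{m_F}$ otherwise. In both cases, $a$ is the leading coefficient of $\lambda_F$ at $p$. Suppose that the lines through $p$ and $p'$ correspond, with the same multiplicities, and that $\tau$ is compatible with $\nu_G$ for every line $G$ through $p$. Then $\tau$ preserves the initial form of $t$ if and only if $\lambda_{F'}\circ\nu_F$ and $\lambda_F$ have the same leading term at $p$.
\end{remark}

\subsection{The plumbing of a blowup}

\begin{lemma}\label{blowup}
Let $\wt X\to X$ and $\wt X'\to X'$ be the blowups at points $p$ and $p'$ over $\Delta$, with exceptional lines $E$ and $E'$. Isomorphisms of plumbings $\wt\nu\colon\wt X\pl\wt X'$ that take $E$ to $E'$ correspond bijectively to pairs $(\nu,\tau)$, where $\nu\colon X\pl X'$ takes $p$ to $p'$, and $\tau\colon T_pX\to T_{p'}X'$ is compatible with $\nu_F$ for every line $F$ through $p$. Moreover, $\wt\nu$ is even if and only if $\nu$ is.
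\end{lemma}

\begin{proof}
The lines through $p$ are those whose strict transforms meet $E$, and $m_E$ is the sum of their multiplicities. So the admissible bijections of lines correspond. Nothing changes for lines that miss $p$. If $p\in F$, then the strict transform $\wt F$ is isomorphic to $F$ and has normal bundle $N_F\otimes\sO_F(-p)$. Thus giving $\wt\nu_{\wt F}$ is the same as giving $\nu_F$, and (P1) holds for one if and only if it holds for the other. The bundle $N_E$ is the tautological bundle on $E=\P(T_pX)$. So giving $\wt\nu_E$ is the same as giving a linear isomorphism $\tau$.

Consider the node $q=\wt F\cap E$. The two identifications given by $T_q\wt X=T_q\wt F\oplus T_qE$ are the tautological ones,
\[
T_q\wt F=T_pF=N_E(q),\qquad T_qE=\operatorname{Hom}(T_pF,N_F(p))=N_{\wt F}(q).
\]
Condition (P2) at $q$ says that $\wt\nu_{\wt F}$ and $\wt\nu_E$ respect both. This means that $\tau$ and $\nu_F$ agree on $T_pF$ and on $N_F(p)$, that is, they are compatible. If $p$ is a node, this also gives (P2) at $p$. Finally, $\lambda_E$ is the pullback to $N_E$ of the initial form of $t$ at $p$. So (P1) for $E$ follows from the other conditions, by Remark \ref{initial}.

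Write divisors on the blowups as $D+aE$ and $D'+a'E'$, with $D,D'$ pulled back. They match if and only if $a=a'$ and $D,D'$ match. Since $(D+aE)^2=D^2-a^2$, the last assertion follows.
\end{proof}

\begin{remark}\label{parity}
An isomorphism of plumbings preserves self-intersections of lines. We can therefore contract corresponding $(-1)$-curves until we reach $\P(\sE)$ and $\P(\sE')$. On $\P(\sE)$, a divisor of degree $a$ on the fibers has square $\equiv a\deg\sE\pmod2$. So by Lemma \ref{blowup}, $\nu$ is even if and only if $\deg\sE\equiv\deg\sE'\pmod 2$. In particular the identity is even, and the existence of an isomorphism of plumbings, or of an even one, does not depend on $\Delta$.
\end{remark}

\subsection{Isotopies}
We now consider families $\sX\to C\times\A^1$ of ruled surfaces, with parameter $s\in\A^1$, in which the lines are $\P^1$-bundles over $\A^1$ and the nodes are sections. Isomorphisms of plumbings of such families are defined using relative tangent bundles. The correspondence of Lemma \ref{blowup} holds, with the same proof, for blowups along a section that is a node for all $s$ or for no $s$.

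\begin{definition}\label{def isotopy}
An \emph{isotopy} is a family $\sX$ with an isomorphism of plumbings $\theta\colon\sX_0\times\A^1\pl\sX$ over $\A^1$, with $\theta_0=\mathrm{id}$, obtained by the following rules.
\begin{enumerate}
\item Let $\sX$ be a $\P^1$-bundle over $C\times\A^1$ that is isomorphic to $\sX_0\times\A^1$ Zariski locally on $C$. If $\theta$ is induced by such an isomorphism over a neighbourhood of $\Delta$, then $(\sX,\theta)$ is an isotopy.
\item Let $(\sX,\theta)$ be an isotopy, let $p$ be a point on a line of $\sX_0$, and let $\wt\sX$ be the blowup along the section $s\mapsto\theta_s(p)$. If $\wt\theta$ induces $\theta$ as in Lemma \ref{blowup}, then $(\wt\sX,\wt\theta)$ is an isotopy.
\end{enumerate}
\end{definition}

\begin{proposition}\label{realization}
For every even isomorphism of plumbings $\nu\colon X\pl X'$, there is an isotopy $(\sX,\theta)$ with $\sX_0=X$, $\sX_1=X'$ and $\theta_1=\nu$.
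\end{proposition}

\begin{proof}
We use induction on the number of lines. Suppose first that $X=\P(\sE)$ and $X'=\P(\sE')$. Then $\nu$ is a collection of isomorphisms between the fibers over $\Delta$. Since $\nu$ is even and $\operatorname{Pic}^0(C)$ is divisible, we may twist $\sE'$ and fix an identification $\det\sE=\det\sE'$.

Both bundles are free near any finite subset of $C$. The group $SL_2(k)$ surjects onto $PGL_2(k)$ and is generated by elementary matrices. So there is an isomorphism $\psi_1\colon\sE\to\sE'$ of determinant $1$, over an open set $C_1\supset\Delta$, that induces $\nu$. Choose another isomorphism $\psi_2$ of determinant $1$ over a nonempty open set $C_2\supset C\setminus C_1$. At the generic point, $\gamma=\psi_2^{-1}\psi_1$ is a product of elementary matrices. Multiplying their off-diagonal entries by $s$, we get $\gamma(s)\in SL_2(k(C)[s])$ with $\gamma(0)=1$ and $\gamma(1)=\gamma$. After removing finitely many points of $C_1$ from $C_2$, this is an automorphism of $\sE$ over $(C_1\cap C_2)\times\A^1$.

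Glue the pullbacks of $\sE$ to $C_1\times\A^1$ and $C_2\times\A^1$ by $\gamma(s)$. The resulting bundle is $\sE$ at $s=0$, and $(\psi_1,\psi_2)$ identifies it with $\sE'$ at $s=1$. Its projectivization, with the product structure over $C_1$, is the required isotopy.

For the induction step, let $\wt\nu\colon\wt X\pl\wt X'$ be even, and contract a pair of corresponding $(-1)$-curves. Lemma \ref{blowup} gives a pair $(\nu,\tau)$ with $\nu$ even. Let $(\sX,\theta)$ be an isotopy realizing $\nu$. It suffices to find a family of isomorphisms
\[
\tau_s\colon T_pX\to T_{\theta_s(p)}\sX_s,
\]
compatible with $\theta_s$ on the lines through $p$, with $\tau_0=\mathrm{id}$ and $\tau_1=\tau$. If $p$ is a node, take the unique family given by (P2). Otherwise the compatible isomorphisms form a torsor under a line bundle on $\A^1$. Such a torsor has a section with any prescribed values at $0$ and $1$.
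\end{proof}

\section{Homotopies on a ruled surface}\label{sec rigidity}

Let $X$ be ruled over a curve $C$ of genus $>0$. A morphism from $X$ to an $\A^1$-rigid variety contracts the fibers, so it factors uniquely through $C$. Hence an isomorphism $\sL(X)\simeq\sL(X')$ for two such surfaces induces an isomorphism of their base curves. In this section we identify the curves in this way, and choose $\Delta$ to contain the images of all singular fibers.

\begin{proposition}\label{necessity}
Every isomorphism $\varphi\colon\sL(X)\to\sL(X')$ over $C$ gives rise to an isomorphism of plumbings $\nu\colon X\pl X'$. If $\varphi$ is induced by an $\A^1$-weak equivalence, then $\nu$ is even.
\end{proposition}

\begin{proof}
We use Notation \ref{lifts}. The maps $f$ and $g$ are $C$-morphisms.

\medskip\noindent\textbf{Step 1: Lines.}
For $V\in Fl/C$, let $\sD(V)$ be the monoid of effective divisors on $V$ supported over $\Delta$. These divisors can be pulled back along every morphism of $Fl/C$, and $\sD$ is a sheaf. It is $\A^1$-invariant, because the irreducible components of $V_c\times\A^1$ correspond to those of the fiber $V_c$. By Lemma \ref{restriction}$(b)$, the pullback $h^*D'$ of $D'\in\sD(X')$ depends only on $[h]$.

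By \eqref{cocycle}, $f^*$ descends to a homomorphism $\sD(X')\to\sD(X)$. By \eqref{inverse}, $g^*$ descends to its inverse. These monoids are free on the lines. So there is a bijection $F\mapsto F'$ with
\begin{equation}\label{lines}
f^*F'=F|_U\quad\text{and}\quad g^*F=F'|_{U'}.
\end{equation}
Since $f$ and $g$ are $C$-morphisms, it preserves the fibers and the multiplicities. It preserves incidence by \eqref{lines}. It also preserves self-intersections, since each line has intersection number $0$ with a fiber.

\medskip\noindent\textbf{Step 2: Lines with at least two nodes.}
Let $F$ be such a line, lying over $c$, and put $m=m_F$.

\smallskip\noindent\emph{Claim.} Let $V\to X$ be \'etale, and let $h_1,h_2\colon V\to X'$ be $C$-morphisms with $[h_1]=[h_2]$. Assume that $h_i^*G'=G|_V$ for all lines $G$. Then $h_1$ and $h_2$ induce the same map $N_F|_V\to N_{F'}$.
\smallskip

It suffices to check this near the generic points of $F|_V$. After shrinking $V$ and extracting an $m$-th root of a unit, we may assume that $t=x^m$ on $V$, where $x$ is an equation of $F|_V$. For $W\in Sm/V$, let $W_0\subset W$ be the smooth divisor $x=0$. Let $\partial$ be the section of its normal bundle with $dx(\partial)=1$. The curve $M=\lambda_{F'}^{-1}(1)\subset N_{F'}$ is finite over the complement of the nodes in $F'$, which is an open subset of $\Gm$. So $M$ is $\A^1$-rigid, and
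\[
\sQ(W)=\operatorname{Hom}_k(W_0,\,M\sqcup\Spec k)
\]
is an $\A^1$-invariant sheaf on $Sm/V$.

Let $h\colon W\to X'$ be a $C$-morphism and let $Z$ be a connected component of $W_0$. For each line $G'$ over $c$, the divisor $h^*G'$ is supported on $W_0$. So $h(Z)$ is either contained in $G'$ or disjoint from it. If $h(Z)$ lies in $F'$ and in no other line, then $t=x^m$ gives $h^*F'=Z$ near $Z$ and $\lambda_{F'}(dh(\partial))=1$. In this case we map $Z$ to $M$ by $dh(\partial)$. Otherwise we map $Z$ to $\Spec k$. By the dichotomy just noted, this construction is functorial in $W$. It defines a morphism $X'|_{Sm/V}\to\sQ$, and the claim follows from Lemma \ref{restriction}$(b)$.

By the claim and \eqref{cocycle}, the map $N_F|_U\to N_{F'}$ induced by $f$ descends to a map of line bundles $\nu_F\colon N_F\to N_{F'}$. The claim also holds with $X$ in place of $X'$. So \eqref{inverse} and its counterpart show that the map obtained from $g$ is inverse to $\nu_F$. Condition (P1) holds because $f^*t=t$.

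\medskip\noindent\textbf{Step 3: The other lines.}
For each node $p=F\cap G$, choose a $k$-point of $U$ over $p$. By \eqref{lines}, $f$ maps it to $p'=F'\cap G'$, and the derivative of $f$ there is an isomorphism $\tau_p\colon T_pX\to T_{p'}X'$. It respects the two tangent lines and the initial form of $t$. It is compatible with $\nu_F$ whenever $F$ is as in Step 2.

Suppose that $p$ is the only node on $F$. Choose an isomorphism $F\to F'$ that takes $p$ to $p'$ and whose derivative at $p$ is given by $\tau_p$. Since $F^2=F'^2$, it lifts to an isomorphism $\nu_F$ of normal bundles. We scale $\nu_F$ so that $\tau_p$ is compatible with it. The sections $\lambda_{F'}\circ\nu_F$ and $\lambda_F$ have the same divisor, so their ratio is a constant. This constant is $1$ by Remark \ref{initial}. If $F$ has no node, then it is a smooth fiber, and we choose $F\to F'$ arbitrarily. We have now constructed $\nu$, with (P2) provided by the maps $\tau_p$.

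\medskip\noindent\textbf{Step 4: Parity.}
Suppose that $\varphi$ is induced by an equivalence $\Phi\colon\LA X\to\LA X'$, which is then over $C$. By Lemma \ref{restriction}$(a)$, it induces equivalences $\Phi^*\colon\sQ(X')\to\sQ(X)$, natural in the $\A^1$-invariant sheaf of spaces $\sQ$ on $Fl/C$. For $\sQ=\sD$ this is the map of Step 1. Applying naturality to $\sD\to B\Gm$, $D\mapsto\sO(D)$, we get $\Phi^*F'=F$ in $\operatorname{Pic}(X)$.

The equivalence $\Phi$ also induces an isomorphism of Chow rings. The kernel of the degree map on $CH^2$ of a surface is its maximal divisible subgroup. So $\Phi^*$ multiplies all intersection numbers by one sign $\epsilon$. Let $D$ and $D'$ match, and put $D_1=\epsilon\,\Phi^*D'$. Then $D_1^2=\epsilon D'^2$, and $D_1\cdot F=D\cdot F$ for all lines $F$. The identity of $X$ is even, so $D^2\equiv D_1^2\equiv D'^2\pmod2$.
\end{proof}

\section{Isotopies are \texorpdfstring{$\A^1$-$h$}{A1-h}-cobordisms}\label{sec cobordism}

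We use the following consequence of the gluing theorem of Morel and Voevodsky.

\begin{lemma}\label{gluing}
Let $R_0$ be a closed subscheme of a scheme $R$, with open complement $R_1$. Let $P\to\sP$ be a morphism of smooth $R$-schemes. Suppose that both become $\A^1$-contractible over $R_1$, and that the morphism becomes an $\A^1$-weak equivalence over $R_0$. Then it is an $\A^1$-weak equivalence over $R$.
\end{lemma}

\begin{proof}
Let $i\colon R_0\to R$ be the inclusion. By \cite[\S3, Theorem 2.21]{MV}, the homotopy pushout of $R_1\leftarrow P_{R_1}\to P$ in $\sH(R)$ is $i_*(P_{R_0})$. The left arrow is an equivalence, so $P\simeq i_*(P_{R_0})$. The same holds for $\sP$, compatibly.
\end{proof}

\begin{remark}
It would not be enough to assume that the morphism is an equivalence over $R_1$. Over $R=\Spec k[t]$, let $G_j=\Spec k[t,x,(1+t^jx)^{-1}]$. The map $G_2\to G_1$, $x\mapsto tx$, is an isomorphism where $t\ne0$, and both fibers over $0$ are affine lines. But $G_1$ and $G_2$ are $\A^1$-invariant sheaves on $Sm/R$, so the map is not an $\A^1$-weak equivalence.
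\end{remark}

A ruled surface need not be smooth over its base, and its general fiber is not contractible. To apply Lemma \ref{gluing}, we remove a section and then pass to a torus bundle that is smooth over a larger base. This torus bundle is a standard device of logarithmic geometry. The covers $\lambda_F^{-1}(1)$, which occur among its fibers over the larger base, are those used by Denef and Loeser \cite{DL} to describe the motivic nearby fiber.

\begin{theorem}\label{cobordism}
Every isotopy $\sX\to\A^1$ is an $\A^1$-$h$-cobordism.
\end{theorem}

\begin{proof}
The morphism $\sX\to\A^1$ is smooth and projective. Replacing $s$ by $1-s$ and $\theta_s$ by $\theta_{1-s}\theta_1^{-1}$ gives another isotopy. So it suffices to show that the inclusion of $X=\sX_0$ in $\sX$ is an $\A^1$-weak equivalence.

\medskip\noindent\textbf{Step 1: Removing a section.}
By Zariski descent, it suffices to treat $X_B\to\sX_B$ for all open sets $B$ contained in a member of some open cover of $C$. We may thus assume that the $\P^1$-bundle from which $\sX_B$ is obtained is $B\times\P^1\times\A^1$. If $B$ misses $\Delta$, there is nothing to prove. So assume that $B\cap\Delta=\{c\}$, that $t$ is regular on $B$ with $c$ as its only zero, and that $\theta$ induces the product structure on the fiber of this bundle over $c$.

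Let $F_1,\dots,F_n$ be the lines of $X$ over $c$, with multiplicities $m_i$, where $F_1$ is the strict transform of $\{c\}\times\P^1$. Let $\sF_1,\dots,\sF_n$ be the corresponding lines of $\sX$. By Definition \ref{def isotopy}, the centers of the blowups project to finitely many constant sections $\{(c,y)\}\times\A^1$. Choose $y_0\in\P^1$ different from these points $y$. Let $\sY\subset\sX_B$ be the complement of $B\times\{y_0\}\times\A^1$, and let $Y\subset X_B$ be its fiber at $s=0$.

The scheme $\sX_B$ is covered by $\sY$ and the complement of $\sF_2\cup\dots\cup\sF_n$. The latter open set, and its intersection with $\sY$, are products with $\A^1$. So it remains to show that $Y\to\sY$ is an $\A^1$-weak equivalence. Over a closed point $b\ne c$ of $B$, the fiber of $\sY$ is $Y_b\times\A^1$. The same holds for the reduced fibers over $c$, since the isomorphisms $F_i\times\A^1\to\sF_i$ given by $\theta$ agree at the nodes. By Lemma \ref{restriction}$(c)$, it suffices to show that $Y\to\sY$ is an $\A^1$-weak equivalence on $Fl/B$.

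\medskip\noindent\textbf{Step 2: A smooth model.}
Put
\[
R=\Bigl\{(b,a_1,\dots,a_n,w)\in B\times\A^n\times\Gm\ \Bigm|\ t(b)=w\prod_ia_i^{m_i}\Bigr\}.
\]
Let $R_0\subset R$ be defined by $\prod a_i=0$, and let $R_1\simeq(B\setminus c)\times\Gm^n$ be its complement. Let $P\to Y$ be the $\Gm^n$-torsor of tuples $(e_1,\dots,e_n)$, where $e_i$ is a basis of $\sO(F_i)$. On $P$, write the canonical section of $\sO(F_i)$ as $x_ie_i$. Then $x_i$ is an equation of the preimage of $F_i$, so $w=t/\prod x_i^{m_i}$ is a unit. The functions $x_1,\dots,x_n,w$ define a $B$-morphism $P\to R$. We define $\sP\to\sY$ and $\sP\to R$ in the same way. We claim that Lemma \ref{gluing} applies to the inclusion $P\to\sP$.

Over $R_1$, the schemes $P$ and $\sP$ are $R_1\times\A^1$ and $R_1\times\A^2$. They are smooth and $\A^1$-contractible there.

Next we check smoothness over $R_0$, near which $(a_1,\dots,a_n,w)$ are \'etale coordinates on $R$. Let $p\in Y$ lie over $c$, and let $J=\{i\mid p\in F_i\}$. Choose local equations $f_i$ of the $F_i$ at $p$, with $f_i=1$ for $i\notin J$, and write $t=u\prod f_i^{m_i}$. In suitable fiber coordinates $\xi_i$ on $P$ we have
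\[
x_i=f_i/\xi_i,\qquad w=u\prod_i\xi_i^{m_i}.
\]
At a point over $p$, the form $dx_i$ is a nonzero multiple of $df_i$ if $i\in J$, and of $d\xi_i$ if $i\notin J$. For $i\in J$, the coefficient of $d\xi_i$ in $dw$ is nonzero, because $m_i\neq0$ in $k$. Since $J$ is nonempty, $dx_1,\dots,dx_n,dw$ are linearly independent. Hence $P\to R$ is smooth, and the same computation applies to $\sP\to R$.

Finally, $P_{R_0}$ and $\sP_{R_0}$ are the restrictions of the two torsors to the reduced fibers over $c$. We show that $\theta$ gives an $R_0$-isomorphism
\begin{equation}\label{product}
P_{R_0}\times\A^1\simeq\sP_{R_0},
\end{equation}
equal to the identity at $s=0$. Fix $j$. On $F_j$, the bundle $\sO(F_j)$ is $N_{F_j}$, which $\theta$ identifies with $N_{\sF_j}$. On $F_i$ for $i\ne j$, it is $\sO_{F_i}(F_i\cap F_j)$, which we transport by the isomorphism $F_i\times\A^1\to\sF_i$. At a node $p=F_i\cap F_j$, the two descriptions of its fiber are related by the projection $T_pF_i\to N_{F_j}(p)$. So the two identifications agree at $p$, by (P2). At the other nodes they agree because the canonical section is a basis. Thus $\theta$ identifies the restrictions of $\sO(F_j)$ and $\sO(\sF_j)$ to the reduced fibers, together with their canonical sections.

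This gives an isomorphism \eqref{product} that preserves the functions $x_j$. On the component lying over $F_i$, we have
\[
w\prod_{j\ne i}x_j^{m_j}=\lambda_{F_i}(e_i).
\]
So it also preserves $w$, by (P1). Lemma \ref{gluing} now shows that $P\to\sP$ is an $\A^1$-weak equivalence over $R$.

\medskip\noindent\textbf{Step 3: Descent.}
For $V\in Fl/B$, let $\sA(V)$ be the set of tuples $(D_1,\dots,D_n)$ of effective divisors on $V$ with $\sum m_iD_i=\dv(t)$. This is a presheaf on $Fl/B$. The divisors $F_i$ and $\sF_i$ define compatible morphisms $Y\to\sA$ and $\sY\to\sA$. The presheaf $\sA$ is the colimit of the representable presheaves $V\to\sA$. Colimits of presheaves commute with base change, and $\A^1$-weak equivalences are stable under colimits. So it suffices to show that
\begin{equation}\label{basechange}
Y\times_\sA V\to\sY\times_\sA V
\end{equation}
is an $\A^1$-weak equivalence for every $V$ and every $(D_i)\in\sA(V)$.

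By Zariski descent on $V$, we may assume that $D_i=\dv(d_i)$. The functions $d_1,\dots,d_n$ and $t/\prod d_i^{m_i}$ define a $B$-morphism $V\to R$. Let $W\to V$ be a morphism in $Fl/B$. The $d_i$ are nonzerodivisors on $W$, because they divide $t$. Hence a $B$-morphism $h\colon W\to Y$ satisfies $h^*F_i=D_i|_W$ for all $i$ if and only if it has a lift to $P$ under which each $x_i$ pulls back to $d_i$. Such a lift is unique, and it is automatically an $R$-morphism. The same holds for $\sY$. Therefore \eqref{basechange} is represented by
\[
P\times_RV\to\sP\times_RV.
\]
By Step 2, this is an $\A^1$-weak equivalence of smooth $V$-schemes. The forgetful functor $Sm/V\to Fl/B$ preserves Nisnevich covers, their \v Cech nerves, and products with $\A^1$. Its extension by colimits therefore preserves $\A^1$-weak equivalences. This completes the proof.
\end{proof}

\section{The classification}\label{sec general}

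\noindent\textbf{Proof of Theorem \ref{ruled}.}
The conditions in $(a)$ and $(b)$ are necessary by Proposition \ref{necessity}. An even isomorphism of plumbings gives a smooth projective $\A^1$-$h$-cobordism, by Proposition \ref{realization} and Theorem \ref{cobordism}. This proves $(b)$.

For $(a)$, it remains to consider an isomorphism of plumbings $X\pl X'$ that is not even. Let $X''$ be an elementary transform of $X'$ in the fiber over a point $c\notin\Delta$. By Remark \ref{parity}, the resulting isomorphism $X\pl X''$ is even. So $\pz(X)\simeq\pz(X'')$. The surfaces $X'$ and $X''$ are isomorphic over $C\setminus c$. By Lemma \ref{restriction}$(a)$, so are the sheaves $\pz(X')$ and $\pz(X'')$. Over $C\setminus\Delta$, both sheaves map isomorphically to $C\setminus\Delta$, since any two sections of a $\P^1$-bundle are locally $\A^1$-homotopic. These two isomorphisms necessarily agree on the overlap, and so they glue. \qed

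\medskip
\noindent\textbf{Proof of Theorem \ref{main}.}
If one of the surfaces is not uniruled, the theorem follows from Proposition \ref{nonuniruled}. A rational surface is $\A^1$-connected \cite{AM}. So it is not $\A^1$-weakly equivalent to a surface that maps onto a curve of genus $>0$. If both surfaces are ruled over such curves, we apply Theorem \ref{ruled}$(b)$.

Suppose that both are rational. By \cite[Theorem 3.2.1]{AM}, a rational surface is $\A^1$-weakly equivalent to $\P^1\times\P^1$ or to the blowup of $\P^2$ at a fixed set of $n\ge0$ points. Moreover, $\A^1$-weakly equivalent rational surfaces are $\A^1$-$h$-cobordant \cite[Section 1]{AM}. The surfaces in this list are distinguished by the Picard number and the parity of the intersection form, and both are determined by the Chow ring. \qed

\begin{example}\label{example}
Let $C$ have genus $>0$, and let $X$ be the blowup of $\P(\sE)$ at $r\ge2$ distinct points of the fiber over $c$. The strict transform of that fiber is the only line with more than one node. By Theorem \ref{ruled} and Lemma \ref{blowup}, the following are complete invariants of the $\A^1$-homotopy type of such a surface:
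\begin{itemize}
\item the pointed curve $(C,c)$;
\item the unordered set of $r$ points of $\P^1$, up to projective equivalence;
\item the parity of $\deg\sE$.
\end{itemize}
For $r\ge4$, we get $r-3$ moduli of homotopy types among birational surfaces with isomorphic motives.

Now take $r=4$, and blow up one more point, not a node, on each exceptional curve. The new centers amount to four sections of $\P(\sE)$ modulo $t^2$, which have a cross-ratio in $k[t]/(t^2)$. The homotopy type sees only its constant term. Indeed, for a fixed $\nu$ in Lemma \ref{blowup}, the map $\tau$ can be chosen to take any point of $E$ other than the node to any such point of $E'$.
\end{example}

\begin{remark}
Sections \ref{sec rigidity} and \ref{sec cobordism} both use that the multiplicities of the lines are invertible in $k$. We do not know the classification in characteristic $p$.
\end{remark}

\section{Iterations of \texorpdfstring{$\sS$}{S} in higher dimensions}\label{sec iterations}

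We first construct a quasi-affine example. It contains a sequence of curves, each of which is contracted only one step after the previous one. Let $V=\A^1\setminus\{1\}$ and $W=\A^1\setminus\{0,1\}$, and put
\begin{align*}
Y_1&=\Gm\times\bigl((V\times\A^1)\setminus\{(0,0),(0,1)\}\bigr), & Y_3&=\Gm\times W\times\A^1,\\
Y_2&=\A^2\setminus\{(0,0),(0,1)\}, & Y_4&=W\times\A^1 .
\end{align*}
We write $(a,v,u)$ for the coordinates on $Y_1$. Let $Y$ be obtained by attaching $Y_3$ and $Y_4$ to $Y_1\sqcup Y_2$ along $\{0,1\}\subset\A^1$, as follows:
\begin{itemize}
\item the line $\{(a,w)\}\times\A^1\subset Y_3$ joins $(a,0,w)\in Y_1$ to $(2a,w,0)\in Y_1$;
\item the line $\{w\}\times\A^1\subset Y_4$ joins $(1,0,w)\in Y_1$ to $(0,w)\in Y_2$.
\end{itemize}
To see that $Y$ exists, perform the same gluing with $V$ and $W$ replaced by $\A^1$ and with no points removed. This is a pushout of affine schemes along a closed immersion and a finite morphism, so it is affine and of finite type (see \cite{Ferrand}). It contains $Y$ as an open subscheme. Thus $Y$ is quasi-affine, reduced and connected. The map $\coprod Y_i\to Y$ is finite, and every field-valued point lifts along it. Hence every morphism from a smooth connected curve to $Y$ lifts to some $Y_i$.

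For $j\ge0$, define $\gamma_j\colon W\to Y$ by $w\mapsto(2^j,0,w)$. Fix $w_0\in W(k)$ and put $y_j=\gamma_j(w_0)$.

\begin{proposition}\label{quasiaffine}
All the points $y_j$ have the same image in $\sL(Y)(k)$. For every $n$, the points $y_0$ and $y_{n+1}$ have distinct images in $\sS^n(Y)(k)$.
\end{proposition}

\begin{proof}
Let $*\in\sL(Y)(k)$ be the class of $(1,0)\in Y_2$. Using $Y_4$ and the homotopy $(s,(1-s)w)$ in $Y_2$, we see that $[\gamma_0]$ is the constant section $*$. Suppose that $[\gamma_j]=*$, and consider
\[
\delta\colon V\times W\to Y_1,\qquad(v,u)\mapsto(2^{j+1},v,u).
\]
On $W\times W$, it is homotopic to $(2^{j+1},v,0)$ by scaling $u$, and then to $\gamma_j(v)$ through $Y_3$. So $[\delta]$ glues with the constant section $*$ on $\Gm\times W$ to a section of $\sL(Y)$ on $\A^1\times W$. This section is $[\gamma_{j+1}]$ at $v=0$ and $*$ at $v=1$. Hence $[\gamma_{j+1}]=*$, which proves the first assertion.

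Let $Q_n$ be the set obtained from $(\Gm\times W)(k)$ by collapsing $\{1,2,4,\dots,2^n\}\times W(k)$ to a point $o$. Define $\rho_n\colon Y(k)\to Q_n$ as follows. It is $o$ on $Y_2$ and $Y_4$, it is the projection $(a,w)$ on $Y_3$, and on $Y_1$ it is
\[
\rho_n(a,v,u)=\begin{cases}(a,u)&\text{if }v=0,\\(a/2,v)&\text{if }v\ne0.\end{cases}
\]
These formulas respect the gluing, and $\rho_n(y_0)\ne\rho_n(y_{n+1})$. We show by induction that $\rho_n$ factors through the quotient $\sS^n(Y)(k)$ of $Y(k)$. This is trivial for $n=0$.

Assume it for $n$. A homotopy in $\sS^n(Y)(\A^1)$ then gives a map $\eta\colon\A^1(k)\to Q_n$. We must show that $\eta$ becomes constant in $Q_{n+1}$. Lift the homotopy to $h\colon T\to\coprod Y_i$ on a Nisnevich cover $T\to\A^1$. On a connected component $T_\alpha$ that maps to $Y_1$ or $Y_3$, define $r_\alpha\colon T_\alpha\to\Gm\times V$ by whichever of the formulas $(a,w)$, $(a,u)$, $(a/2,v)$ applies at its generic point. Then $r_\alpha$ takes values in $\Gm\times W$ and represents $\eta$, except at finitely many points. At an exceptional point we have $r_\alpha=(a',0)$ for some $a'$, and $\eta$ is represented by an element of $\{2a'\}\times W$. Note that each $T_\alpha$ has cofinite image in $\A^1$.

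\smallskip\noindent\textbf{Case A:} $\eta$ takes the value $o$ infinitely often. Then the first coordinate of each $r_\alpha$ is a constant $2^j$ with $0\le j\le n$. So every value of $\eta$ is $o$ or lies in $\{2^{n+1}\}\times W$. Hence $\eta$ is constant in $Q_{n+1}$.

\smallskip\noindent\textbf{Case B:} $\eta$ takes the value $o$ only finitely often. Then every $T_\alpha$ maps to $Y_1$ or $Y_3$. The $r_\alpha$ agree on a dense subset of $T\times_{\A^1}T$, so they descend to a morphism $\A^1\to\Gm\times V$. This morphism is constant. Hence there are no exceptional points, and $\eta$ is constant.
\end{proof}

The passage from $Y$ to a smooth projective variety follows the pattern of the examples in \cite[Section 4]{BHS}.

\medskip
\noindent\textbf{Proof of Theorem \ref{iterations}.}
Let $\overline Y$ be a projective closure of $Y$. Let $C$ be a smooth projective curve of genus $>0$, and let $i\colon\{c\}\to C$ be a closed point. Let $Z$ be the blowup of $\overline Y\times C$ along $(\overline Y\setminus Y)\times\{c\}$. It is projective and connected, and contains $Y\times C$ as a dense open subscheme. The sections $\sigma_j=\{y_j\}\times C$ all have the same class in $\sL(Z)(C)$. This follows from Proposition \ref{quasiaffine}, applied to the map from $Y$ to the $\A^1$-invariant sheaf $\sL(Z)(-\times C)$.

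Let $T\in Sm/C$ and let $h\colon T\to Z$ be a $C$-morphism. The pullback of the exceptional divisor is a divisor supported on the smooth fiber $T_c$. So each connected component of $T_c$ is mapped either into the exceptional divisor or into $Y\times\{c\}$. Sending the components of the first kind to $y_0$, we get a morphism $Z|_{Sm/C}\to i_*Y$, where $(i_*\sF)(T)=\sF(T_c)$. There is a natural map $\sS(i_*\sF)\to i_*\sS(\sF)$. By Lemma \ref{restriction}$(a)$, we therefore obtain morphisms
\[
\sS^n(Z)|_{Sm/C}\to i_*\sS^n(Y),
\]
which take $\sigma_j$ to $y_j$. By Proposition \ref{quasiaffine}, $\sigma_0$ and $\sigma_{n+1}$ are distinct in $\sS^n(Z)(C)$.

It remains to realize $Z$ as a fiber over a rigid base. Embed $Z$ in $\P^N$ as the zero locus of a nonzero $r$-tuple of forms of degree $d$. Let $\Pi$ be the projective space of all such tuples, and let $I\subset\P^N\times\Pi$ be the universal zero locus. It is a projective bundle over $\P^N$, and so it is smooth. Choose an abelian variety $A$ with a finite surjective morphism to $\Pi$. By Kleiman's transversality theorem \cite{Kleiman}, $I\times_\Pi A$ is smooth once this morphism is composed with a general automorphism of $\Pi$. Its fiber over some point of $A$ is $Z$. Let $X$ be the connected component containing this fiber.

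Since $A$ is $\A^1$-rigid, Lemma \ref{restriction}$(a)$ shows that $\sS^n(Z)$ is a fiber of $\sS^n(X)\to A$. So $\sigma_0$ and $\sigma_{n+1}$ are distinct in $\sS^n(X)(C)$, although they agree in $\sL(X)(C)$. Thus $\sS^n(X)\to\sL(X)$ is not injective for any $n$. Consequently $\sS^n(X)\to\sS^{n+1}(X)$ is never an isomorphism, and $\sS^n(X)$ is never $\A^1$-invariant. \qed

\end{document}
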